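\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\cac}{\mathsf{s}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ch}{ch}

\newtheorem{defn}[subsection]{Definition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{example}{Example}

\begin{document}

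\title[Unitary representations and spectra of Bethe subspaces]{Unitary representations of holonomy Lie algebras and spectra of Bethe subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to the Drinfeld--Kohno theorem for all root systems. Every finite-dimensional representation of a generalized braid group in which the generators are self-adjoint is the monodromy of a unique KZ type connection with Hermitian residues. The same holds for affine braid groups and trigonometric connections, after an isogeny and a choice of exponents at infinity. Both statements come from a polar decomposition of local systems on an arbitrary real variety. Next, we show that in every unitary representation of the trigonometric holonomy Lie algebra the joint eigenspaces of the Bethe subspaces form an unramified covering of the compact real form of the De Concini--Gaiffi model $X_\Phi$. No cyclicity or simplicity of spectrum is assumed. Finally, we identify the monodromy of this covering, an action of the affine cactus group, with the limit at $q=0$ of the corresponding representation of the affine braid group.
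\end{abstract}

\maketitle

\section{Introduction}

\subsection{Bethe subspaces}
Let $\Phi$ be an irreducible reduced root system with Weyl group $W$. Put $\fh=\Hom(\bz\Phi,\bc)$ and $T=\Hom(\bz\Phi,\bc^\times)$, and let $T^{reg}$ be the complement of the subtori $\{e^\alpha=1\}$. The \emph{trigonometric holonomy Lie algebra} $\ft^{trig}_\Phi$ of Toledano Laredo \cite{tl} has generators $t_\alpha=t_{-\alpha}$ for $\alpha\in\Phi$ and $\delta(h)$, linear in $h\in\fh$. With $\tau(h)=\delta(h)+\frac12\sum_{\alpha>0}\alpha(h)t_\alpha$, its relations are
$$
[\tau(h),\tau(h')]=0,\qquad [t_\alpha,\delta(h)]=0\ \text{ if }\alpha(h)=0,\qquad \Big[t_\alpha,\sum_{\beta\in\Psi}t_\beta\Big]=0,
$$
the last one for each closed rank $2$ subsystem $\Psi$ containing $\alpha$. They imply that for $C\in T^{reg}$ the Hamiltonians
$$
BH(C,h)=\tau(h)-\sum_{\alpha>0}\frac{e^\alpha(C)}{e^\alpha(C)-1}\,\alpha(h)t_\alpha,\qquad h\in\fh,
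$$
commute. Their span $Q(C)$ is the \emph{Bethe subspace}.

Ilin and Rybnikov \cite{ir} extend the family $Q(C)$ to the minimal wonderful model $X_\Phi\supset T^{reg}$ of De Concini and Gaiffi \cite{dcg}. They propose that $X_\Phi$ controls the spectra of Bethe type algebras in a wide range of representations. For Kirillov--Reshetikhin modules over the Yangian they expect the spectrum to be unramified over the compact real form $X_\Phi^{comp}$, with monodromy given by the affine cactus group acting on a crystal. Theorems of this kind are proved in \cite{hkrw} for Gaudin algebras and in \cite{imr,kmr} for Yangians of type $A$. These proofs depend on higher Hamiltonians and on a cyclicity theorem specific to the model.

We show that the covering, and its description by a limit $q\to0$, already follow from the relations of $\ft^{trig}_\Phi$ and from unitarity. We also describe the unitary representations in terms of braid groups.

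\subsection{Unitary representations}
All representations in this paper are finite-dimensional. A representation of $\ft_\Phi^{trig}$ on a Hilbert space $V$ is \emph{unitary} if
$$
t_\alpha^*=t_\alpha,\qquad \delta(h)^*=-\delta(h)\quad\text{for }h\in\fh_\br .
$$
It is a \emph{unitary $\ft_\Phi^{trig}\rtimes W$-module} if in addition $W$ acts unitarily, with $wt_\alpha w^{-1}=t_{w\alpha}$ and $w\delta(h)w^{-1}=\delta(wh)$. Writing $C=\exp(2\pi i x)$ with $x\in\fh$, we collect the Hamiltonians into the $1$-form
\begin{equation}\label{eq:omega}
\omega=-2\pi i\,BH(C,dx)=\sum_{\alpha>0}t_\alpha\, d\log\sin\pi\alpha(x)-2\pi i\,\delta(dx).
\end{equation}
For $\kappa>0$ put $q=e^{-\pi\kappa}$. The connection $d-i\kappa\omega$ is flat and $W$-equivariant. Its monodromy is a representation $\rho_q$ of the extended affine braid group $\widehat B=\pi_1^W(T^{reg})$ on $V$.

The group $\widehat B$ is generated by elements $\sT_j$, indexed by the nodes of the affine Dynkin diagram, and by a finite group $\Omega$ of diagram automorphisms. We call a representation of $\widehat B$ on a Hilbert space a \emph{$*$-representation} if the $\sT_j$ are self-adjoint and $\Omega$ acts unitarily. We write $Y_j\in\widehat B$ for the Bernstein element attached to the fundamental coweight $\varpi_j^\vee$, that is, the loop around the toric divisor $\{e^{\alpha_j}=0\}$.

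These notions have rational versions for any finite Coxeter group $W$. There $\omega=\sum_{\alpha>0} t_\alpha\,d\log\alpha$, the holonomy Lie algebra $\ft_\Phi$ is defined by the relation $\omega\wedge\omega=0$ \cite{ko}, and $\widehat B$ is replaced by the generalized braid group $B_W$.

\subsection{A converse to the Drinfeld--Kohno theorem}
The monodromy of a unitary module is a $*$-representation. Our first result says that this construction can be inverted at a fixed numerical value of $q$.

\subsection*{Theorem A}
\emph{Fix $q=e^{-\pi\kappa}\in(0,1)$.
\begin{enumerate}
\item For any finite Coxeter group $W$, monodromy is an equivalence between unitary $\ft_\Phi\rtimes W$-modules and $*$-representations of $B_W$.
\item Let $\Lambda_0\subset\br$ be a subgroup with $\Lambda_0\cap\bz=0$. Monodromy is an equivalence between
\begin{itemize}
\item unitary $\ft^{trig}_\Phi\rtimes W$-modules in which the eigenvalues of all $\kappa\tau(\varpi_j^\vee)$ have imaginary parts in $\Lambda_0$, and
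\item $*$-representations of $\widehat B$ in which the eigenvalues of all $Y_j$ lie in $e^{2\pi i\Lambda_0}\,\br_{>0}$.
\end{itemize}
\item Every $*$-representation of $\widehat B$ is the monodromy of an equivariant connection $d-i\kappa\omega$ with
$$
\omega=\sum_{\alpha>0}\ \sum_{k\in\bz/N}t_{\alpha,k}\,d\log\sin\frac{\pi(\alpha(x)-k)}{N}-2\pi i\,\delta(dx)
$$
for some $N\geq1$, where the $t_{\alpha,k}$ are Hermitian and the $\delta(h)$, $h\in\fh_\br$, are skew-Hermitian.
\end{enumerate}}

Thus every solution of the braid relations in invertible Hermitian matrices defines a family of commuting Hermitian Hamiltonians of Gaudin or Bethe type. It also lies in a one-parameter family of solutions, so it has a classical limit $q\to1$ and can be studied as $q\to0$. We deduce Theorem~A from Theorem~\ref{th:polar}, which holds on any smooth real variety with a real point.

\begin{rem}
For the sphere with three holes, the correspondence between Hermitian residues and local systems with a reality condition was found by Alekseev and Malkin \cite{am}. In higher dimension the residues must satisfy quadratic relations, and the main point is to show that a certain vector bundle is trivial. For representations close to the trivial one, the Riemann--Hilbert problem on a trivial bundle was solved by Hain \cite{ha}. Theorem~A has no smallness assumption.
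\end{rem}

\subsection{The spectrum over the wonderful model}
Suppose that $Q(C)$ acts diagonalizably on $V$ for generic $C$, and let $P_a(C)$ be the projections onto its joint eigenspaces. They are multivalued algebraic functions of $C$.

\subsection*{Theorem B}
\emph{\begin{enumerate}
\item For every such representation $V$ of $\ft^{trig}_\Phi$ there is a divisor $D_V\subset X_\Phi$ with the following property. Near any point outside $D_V$, the $P_a$ are single-valued and holomorphic. At any point of $D_V$, the function $\max_a\|P_a\|$ tends to infinity.
\item If $V$ is unitary, then it satisfies the assumption and $D_V$ does not meet $X_\Phi^{comp}$. So the joint eigenspaces form an unramified covering $\cS_V\to X_\Phi^{comp}$.
\end{enumerate}}

In particular, for unitary $V$ the subalgebra of $\End V$ generated by $Q(C)$ has a unique limit as generic complex $C$ tends to a point of $X^{comp}_\Phi$, and this limit is semisimple. In the language of \cite{afv} and \cite[Section 6]{ir}, the normalization of the Lagrangian spectrum is \'etale over a Zariski neighborhood of $X_\Phi^{comp}$.

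\begin{rem}
In one variable, part (2) is Rellich's theorem on analytic families of Hermitian matrices. In several variables Rellich's theorem fails, and in general one has to blow up the parameter space \cite{kp}. Theorem~B says that the blow-ups defining $X_\Phi$ suffice for all unitary representations at once.
\end{rem}

\subsection{The monodromy of the spectrum}
Let $I$ run over the proper connected subdiagrams of the affine Dynkin diagram. Let $w_I$ be the longest element of the corresponding finite Coxeter group, and let $\Delta_I\in\widehat B$ be its positive lift. The group $\pi_1^W(X^{comp}_\Phi)$ is generated by $\Omega$ and by the affine cactus involutions $\cac_I$. The element $\cac_I$ crosses one boundary divisor $D_I$ of $X_\Phi$, see \S\ref{ss:braid}.

Let $V$ be a unitary $\ft^{trig}_\Phi\rtimes W$-module. Let $\cS$ be the fiber of $\cS_V$ over the base point, and let $V=\bigoplus_{a\in\cS}V_a$ be the corresponding decomposition, with projections $P_a$. Denote by $c_I(a)$ the residue along $D_I$ of the eigenvalue of $\omega$ on the sheet $a$. The operator $\rho_q(\Delta_I)$ is self-adjoint, so it has a sign and an absolute value.

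\subsection*{Theorem C}
\emph{There are unitary operators $K_I$ with $K_IV_a=V_{\cac_I(a)}$ and real numbers $\phi_I(a)$, all independent of $q$, such that as $q\to0$
$$
\sgn\rho_q(\Delta_I)=K_I\sum_{a\in\cS}e^{i\kappa\phi_I(a)}P_a+o(1),\qquad
\log_q|\rho_q(\Delta_I)|=\sum_{a\in\cS}c_I(a)P_a+o(1).
$$}

So the action of the affine cactus group on the spectrum is the crystal limit of the action of the affine braid group. Corollary~\ref{co:crystal} turns this into a criterion for the spectrum to be simple and to coincide with a given crystal. Theorems B and C also hold for the connections in parts (1) and (3) of Theorem~A. Hence every $*$-representation of $B_W$ or $\widehat B$ gives a finite set with a cactus group action.

\begin{rem}
The idea of computing the monodromy of Bethe vectors from the Drinfeld--Kohno theorem at $q=0$ is due to Etingof. Rybnikov \cite{r} carried it out for the $\mathfrak{sl}_2$ Gaudin model, using Varchenko's asymptotic solutions \cite{v} and the description of the crystal commutor by Drinfeld's unitarized $R$-matrix \cite{kt}. Our proof of Theorem~C uses Kato's adiabatic argument \cite{ka}. Theorem~B is what allows it to pass through the boundary.
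\end{rem}

\subsection{Some unitary representations}

\subsubsection{Yangians}
The homomorphism $\ft_\Phi^{trig}\to Y(\fg)$ of \cite{tl} is given by $t_\alpha\mapsto x_\alpha^+x_\alpha^-+x_\alpha^-x_\alpha^+$ and $\delta(h)\mapsto-2J(h)$. So a $Y(\fg)$-module is unitary as soon as, for $x$ in the compact form of $\fg$, the operator $x$ is skew-Hermitian and $J(x)$ is Hermitian. Drinfeld's formula for the coproduct of $J(x)$ \cite{dr} shows that this class is closed under tensor products. It contains the minuscule modules with $J(x)=ux$, $u\in i\br$. When $Q(C)$ has generically simple spectrum, $\cS_V$ is also the covering by eigenlines of the full Bethe subalgebra.

\subsubsection{Hecke algebras}
The unitary modules with $t_\alpha=k_\alpha s_\alpha$ are the unitary modules over the graded Hecke algebra. For them, Theorem~A gives an equivalence with unitary modules over the affine Hecke algebra, for any real $W$-invariant function $k$ (Corollary~\ref{co:hecke}). Transfer of unitarity between these two algebras goes back to Barbasch and Moy \cite{bm}, see also \cite{bc}. The proof here uses no classification of modules.

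\subsection{Some further questions}
Our results concern the quadratic Hamiltonians. We do not prove the cyclicity of full Bethe subalgebras conjectured in \cite{ir}, and we do not check the hypotheses of Corollary~\ref{co:crystal} for Kirillov--Reshetikhin modules. It would also be interesting to know whether Theorem~A holds for bounded operators on an infinite-dimensional Hilbert space.

\subsection{Organization of the paper}
Section~2 introduces Hermitian pencils and positive local systems, and relates them to $\ft^{trig}_\Phi$ and $\widehat B$. Theorems A, B and C are proved in Sections 3, 4 and 5 respectively.

\section{Hermitian pencils and positive local systems}

\subsection{Notation}
Let $X$ be a smooth connected complex projective variety of dimension $n$. Let $D\subset X$ be a simple normal crossing divisor, possibly empty, and put $U=X\setminus D$. A \emph{real structure} is an antiholomorphic involution $\sigma$ of $X$ which preserves $D$ and has nonempty fixed locus $X_\br$. Then $X_\br$ is a totally real submanifold of dimension $n$. So every proper subvariety of $X$ meets it in a nowhere dense set.

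For a holomorphic bundle $\cE$, let $\cE^\sigma$ be the holomorphic bundle whose fiber at $x$ is the complex conjugate of $\cE_{\sigma x}$. We use the same notation for coherent sheaves, connections and local systems.

The \emph{exponents} of a logarithmic connection, written locally as $d-A$, are the eigenvalues of the residues of $A$ along the components of $D$. The local monodromies have eigenvalues $e^{2\pi ir}$, where $r$ runs over the exponents. The exponents of $\cE^\sigma$ are conjugate to those of $\cE$.

\begin{defn}
A \emph{positive local system} on $U$ is a complex local system $\cL$ with a flat pairing $\langle\,,\rangle:\cL\otimes\cL^\sigma\to\bc$ whose value at every point of $U_\br$ is a positive definite Hermitian form. Morphisms are morphisms of local systems.
\end{defn}

Since $U$ is connected, such a pairing is nondegenerate everywhere on $U$.

\begin{defn}
A \emph{flat pencil} is a bundle $\cE$ on $X$ with a flat holomorphic connection $\nabla_0$ and a form $\omega\in H^0(X,\Omega^1_X(\log D)\otimes\End\cE)$ such that $\nabla_0\omega=0$ and $\omega\wedge\omega=0$.

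A \emph{Hermitian pencil} is a flat pencil in which $\nabla_0$ has unitary monodromy, together with a pairing that makes $(\cE,\nabla_0)$ a positive local system on $X$ and makes $\omega(v)$ self-adjoint for all $v$ tangent to $U_\br$. Morphisms are bundle maps commuting with $\nabla_0$ and $\omega$.
\end{defn}

All the connections $\nabla_\kappa=\nabla_0-i\kappa\omega$ are flat. If $X$ is simply connected, then a Hermitian pencil is just a Hilbert space $V$ with an $\End V$-valued form $\omega$ as above.

\begin{lem}\label{le:pos}
For a Hermitian pencil and real $\kappa$, the horizontal sections of $\nabla_\kappa$ form a positive local system on $U$.
\end{lem}
\begin{proof}
The $\nabla_\kappa$-derivative of the pairing is a holomorphic $1$-form on $U$ with values in $(\cE\otimes\cE^\sigma)^\vee$. It vanishes on vectors tangent to $U_\br$, since $i\kappa\omega$ is skew-Hermitian there. Hence it vanishes identically.
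\end{proof}

We call a component of $D$ \emph{real} if it contains a point of $X_\br$ at which $D$ is smooth.

\begin{lem}\label{le:local}
The monodromy of a positive local system around a real component of $D$ has positive eigenvalues.
\end{lem}
\begin{proof}
Take a transversal disc with a coordinate in which $\sigma$ is complex conjugation. The sections over its positive and negative real radii form Hilbert spaces $\cL_+$ and $\cL_-$. Let $c,c':\cL_+\to\cL_-$ be the continuations through the upper and the lower half-disc. Flatness of the pairing gives $\langle cv,c'w\rangle=\langle v,w\rangle$. So the monodromy is $(c')^{-1}c=c^*c$.
\end{proof}

\subsection{The variety $X_\Phi$}\label{ss:xphi}
We use the following description from \cite{dcg} and \cite[Section 4]{ir}. Let $\overline T$ be the toric variety of the fan of Weyl chambers. A \emph{layer} is a connected component $Z$ of an intersection of root subtori. Let $\Phi_Z$ be the system of roots with $e^\alpha=1$ on $Z$. The variety $X_\Phi$ is obtained from $\overline T$ by blowing up the closures of the layers with irreducible $\Phi_Z$, in order of increasing dimension. It is smooth, projective and rational, hence simply connected. The boundary $D=X_\Phi\setminus T^{reg}$ has simple normal crossings. It consists of the toric divisors and of one divisor $D_Z$ for each of these layers.

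The involution $\sigma(\exp 2\pi ix)=\exp 2\pi i\bar x$ of $T$ preserves every layer and extends to $X_\Phi$. It exchanges the toric divisors of opposite rays, which are disjoint, so these divisors have no real points. Every layer is a torsion translate of a subtorus, so all the $D_Z$ are real. The fixed locus of $\sigma$ is $X^{comp}_\Phi$, the closure of the regular part of the compact torus.

\begin{prop}\label{pr:pencils}
Formula \eqref{eq:omega} identifies representations of $\ft^{trig}_\Phi$ with flat pencils on $X_\Phi$, and unitary representations with Hermitian pencils. The residue of $\omega$ along $D_Z$ is $\sum_{\alpha\in\Phi_Z^+}t_\alpha$, and its residue along $\{e^{\alpha_j}=0\}$ is $-\tau(\varpi_j^\vee)$.
\end{prop}
\begin{proof}
Since $H^1(X_\Phi,\bc)=0$, the logarithmic $1$-forms on $X_\Phi$ are spanned by the logarithmic differentials of invertible functions on $T^{reg}$. Up to constants, these functions are products of characters and powers of the $e^\alpha-1$. So every $\End V$-valued logarithmic form is given by \eqref{eq:omega} with unique $t_\alpha$ and $\delta$. The equation $\omega\wedge\omega=0$ is equivalent to the relations of $\ft_\Phi^{trig}$, by \cite[Theorem 2.5]{tl} applied to the positive system $-\Phi^+$ and the map $-\tau$. The other statements are read off from the formulas for $\omega$ and $BH$.
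\end{proof}

\subsection{The affine braid group and the affine cactus group}\label{ss:braid}
We have $T=\fh/P^\vee$, where $P^\vee$ is the coweight lattice. The preimage of $T^{reg}$ in $\fh$ is the complement of the hyperplanes $\alpha(x)\in\bz$. Let $\mathsf A$ be the fundamental alcove and $x_0$ its barycenter. Let $\Omega$ be the stabilizer of $\mathsf A$ in $\widehat W=P^\vee\rtimes W$.

An element of $\widehat B$ is an element $w\in\widehat W$ together with a homotopy class of paths from $x_0$ to $w^{-1}x_0$. It acts on the fiber at $x_0$ of an equivariant local system by parallel transport followed by $w$. By \cite{vdl}, $\widehat B$ is the semidirect product of $\Omega$ with the affine Artin group. The generator $\sT_j$ goes from $\mathsf A$ to $s_j\mathsf A$ by a counterclockwise half-turn around the $j$-th wall.

Let $y$ be an interior point of the face of $\mathsf A$ cut out by the walls in $I$. The layer generated by this face has root system with Dynkin diagram $I$. We denote its divisor by $D_I$, and the residue of $\omega$ along $D_I$ by $t_I$. Let $\gamma_I:[-1,1]\to\fh_\br$ be a piecewise analytic path which runs from $x_0$ to $\gamma_I(0)=y$ inside $\mathsf A$, and then to $w_Ix_0$ inside $w_I\mathsf A$. We require it to be analytic near $0$ and transversal there to all the walls through $y$. It defines a path in $X^{comp}_\Phi$ which meets $D$ once, transversally, at a point of $D_I$ where $D$ is smooth.

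We put $\cac_I=(w_I,\gamma_I)\in\pi_1^W(X_\Phi^{comp})$. A generic path in $X_\Phi^{comp}$ passes from alcove to alcove through translates of such crossings. So the $\cac_I$ and $\Omega$ generate $\pi_1^W(X_\Phi^{comp})$. (The $\cac_I$ satisfy the cactus relations, see \cite{djs}; we do not need this.) If instead $\gamma_I$ avoids $0$ by a counterclockwise half-turn in the complexified parameter, we get $\Delta_I\in\widehat B$, see \cite{de3}.

\begin{lem}\label{le:star}
The $W$-equivariant positive local systems on $T^{reg}$, with $W$ preserving the pairing, are the same as the $*$-representations of $\widehat B$.
\end{lem}
\begin{proof}
The involution $\sigma$ acts on $\widehat B$ by inverting each $\sT_j$ and fixing $\Omega$. A scalar product at $x_0$ extends to an invariant flat pairing if and only if $\langle\rho(b)v,\rho(\sigma b)w\rangle=\langle v,w\rangle$ for all $b\in\widehat B$. On the generators, this is the definition of a $*$-representation. The extension is positive on $\mathsf A$ by flatness, and on the other alcoves by equivariance.
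\end{proof}

The reverse of a reduced word for $w_I$ is again a reduced word for $w_I$. So $\Delta_I$ is self-adjoint in every $*$-representation.

\subsection{Crossing a boundary divisor}
Let $V$ be a unitary $\ft_\Phi^{trig}\rtimes W$-module. The group $\widehat W$ acts on it through $W$. Write $\gamma_I^*\omega=H(s)\,ds$. Then $H(s)$ is Hermitian, and $H(s)-t_I/s$ is analytic near $0$. The eigenvalues of $i\kappa t_I$ are imaginary, so no two of them differ by a nonzero integer. Hence there is a unique $F(s)$, holomorphic near $0$ with $F(0)=1$, such that $F(s)|s|^{i\kappa t_I}$ solves
\begin{equation}\label{eq:ode}
\Psi'=i\kappa H\Psi
\end{equation}
on both sides of $0$. Let $\Psi$ be the solution on $[-1,0)$ with $\Psi(-1)=1$. Near $0$ it has the form
\begin{equation}\label{eq:near}
\Psi(s)=F(s)\,|s|^{i\kappa t_I}N
\end{equation}
with $N$ constant. We extend $\Psi$ to the solution on $(0,1]$ given near $0$ by the same formula.

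\begin{lem}\label{le:cross}
The operators $N$ and $\Psi(s)$ are unitary, and
$$
\sgn\rho_q(\Delta_I)=w_I\Psi(1),\qquad |\rho_q(\Delta_I)|=N^{-1}q^{t_I}N.
$$
Moreover, $\rho_q(\Delta_I)$ is unitarily conjugate to $w_Iq^{t_I}$.
\end{lem}
\begin{proof}
The product $\Psi^*\Psi$ is constant on each side of $0$ and tends to $N^*N$ as $s\to0$. This proves unitarity. A half-turn multiplies $|s|^{i\kappa t_I}$ by $q^{t_I}$, so
$$
\rho_q(\Delta_I)=w_I\Psi(1)\cdot N^{-1}q^{t_I}N .
$$
This is the polar decomposition.

For the last claim choose the path with $\gamma_I(-s)=w_I\gamma_I(s)$. Uniqueness of $F$ shows that $\Psi_0=\Psi N^{-1}$ satisfies $\Psi_0(-s)=w_I\Psi_0(s)w_I$. Since $\Psi_0(-1)=N^{-1}$, we get $w_I\Psi(1)=N^{-1}w_IN$.
\end{proof}

\section{Polar decomposition of positive local systems}

\subsection{The statement}
Let $(X,D,\sigma)$ be arbitrary. Fix $\kappa>0$ and an additive subgroup $\Lambda\subset\bc$ with $\overline\Lambda=\Lambda$ and $\Lambda\cap\bz=0$.

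\begin{thm}\label{th:polar}
Taking horizontal sections of $\nabla_\kappa$ is an equivalence between
\begin{itemize}
\item Hermitian pencils such that the exponents of $\nabla_\kappa$ lie in $\Lambda$, and
\item positive local systems on $U$ whose monodromies around the components of $D$ have eigenvalues in $e^{2\pi i\Lambda}$.
\end{itemize}
Every such local system is isometric to one coming from a pencil.
\end{thm}

We use three known results.
\begin{enumerate}
\item[(F1)] A local system on $U$ extends to a bundle on $X$ with a logarithmic connection whose exponents lie in any prescribed set of representatives of $\bc/\bz$ \cite[II.5.4]{de1}.
\item[(F2)] Let $L$ be ample. A bundle $\cE$ which is slope polystable for $L$ and satisfies $c_1(\cE)L^{n-1}=\ch_2(\cE)L^{n-2}=0$ has a flat unitary connection compatible with its holomorphic structure \cite{ns,do,uy}. For $n=1$ the condition on $\ch_2$ is void.
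\item[(F3)] Global holomorphic sections of a flat unitary bundle on $X$ are horizontal. Global logarithmic forms with values in such a bundle are closed \cite{de2,ti}.
\end{enumerate}

\begin{lem}\label{le:extend}
Let $(\cE,\nabla)$ be a flat logarithmic connection with exponents in $\Lambda$. Then every horizontal section over $U$ extends holomorphically to $X$.
\end{lem}
\begin{proof}
A nonzero horizontal section is meromorphic along the smooth part of $D$, since the singularities are regular. Its order along a component is an exponent. So the order lies in $\Lambda\cap\bz=0$. Hartogs' theorem finishes the proof.
\end{proof}

The condition on exponents is preserved by duals, by tensor products and by $\cE\mapsto\cE^\sigma$. So the lemma applies to horizontal homomorphisms and pairings as well.

The next lemma rests on a form of Ohtsuki's residue formula \cite{oh} which is linear in the exponents.

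\begin{lem}\label{le:ch2}
Let $(\cE,\nabla)$ be a flat logarithmic connection with exponents in $\Lambda$, and let $n\geq2$. Then $\ch_2(\cE)L^{n-2}=0$ for every ample $L$.
\end{lem}
\begin{proof}
Cutting by general sections of a power of $L$, we may assume that $X$ is a surface. Let $D_j$ be the components of $D$, and let $R_j$ be the residue along $D_j$. It is a holomorphic endomorphism of $\cE|_{D_j}$.

Let $\nabla'$ be the Chern connection of a Hermitian metric on $\cE$, and let $\Theta$ be $\frac{i}{2\pi}$ times its curvature. The difference $A=\nabla'-\nabla$ is an $\End\cE$-valued $(1,0)$-form. Locally it is the sum of a smooth form and a logarithmic one with residues $R_j$. As currents,
$$
\frac{i}{2\pi}\,\bar\partial A=\Theta-\sum_jR_j\,[D_j].
$$
Multiply by the $\bar\partial$-closed form $\Theta$, take the trace and integrate over $X$. This gives
\begin{equation}\label{eq:ch2}
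2\ch_2(\cE)=\int_X\tr(\Theta\wedge\Theta)=\sum_j\int_{D_j}\tr(R_j\Theta).
\end{equation}

Since $R_j$ is holomorphic, the $j$-th integral does not change if we replace $\nabla'|_{D_j}$ by any other smooth connection compatible with the holomorphic structure. The eigenvalues of $R_j$ are constant. So on the curve $D_j$ there is a complete flag of $R_j$-stable subbundles, and $R_j$ acts on its quotients $M_k$ by exponents $r_k$. Using a connection that preserves this flag, we get
$$
\int_{D_j}\tr(R_j\Theta)=\sum_kr_k\deg M_k\in\Lambda .
$$
The left side of \eqref{eq:ch2} is the integer $c_1^2-2c_2$. It lies in $\Lambda$, so it is zero.
\end{proof}

\begin{lem}\label{le:stable}
Let $\cE$ be a bundle on $X$ with a nondegenerate holomorphic pairing $\cE\otimes\cE^\sigma\to\mathcal O_X$ which is positive definite on $U_\br$. Let $L$ be ample with $L^\sigma\simeq L$. Then $\cE$ is polystable of degree $0$.
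\end{lem}
\begin{proof}
For a saturated subsheaf $\cF\subset\cE$, the pairing gives a map
$$
\varphi:\ \cF\longrightarrow\cE\longrightarrow(\cF^\sigma)^\vee .
$$
At a general real point, $\cF$ is a subbundle, and $\varphi$ is invertible by positivity. So $\det\varphi$ is a nonzero section of a line bundle of degree $-\deg\cF-\deg\cF^\sigma=-2\deg\cF$. Therefore $\deg\cF\leq0$, with equality if and only if $\det\varphi$ has no zeros. In particular $\deg\cE=0$, and $\cE$ is semistable.

If $\deg\cF=0$, then $\varphi$ is an isomorphism outside codimension $2$. Both sheaves are reflexive, so $\varphi$ is an isomorphism. Since $\varphi$ factors through $\cE$, the sheaf $\cF$ is a direct summand of $\cE$. Splitting off such subsheaves of minimal rank one at a time, we write $\cE$ as a direct sum of stable bundles of degree $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:polar}]
The functor is well defined by Lemma~\ref{le:pos}, and it is clearly faithful. Consider a morphism between the local systems of two pencils. It extends to a holomorphic bundle map by Lemma~\ref{le:extend}. This map commutes with $\nabla_0$ by (F3). It also commutes with $\nabla_\kappa$, hence with $\omega$. So the functor is full.

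Now let $\cL$ be a positive local system as in the theorem. By (F1) it has a logarithmic extension $(\cE,\nabla)$ with exponents in $\Lambda$. The pairing is a horizontal isomorphism $\cE\to(\cE^\sigma)^\vee$ over $U$. By Lemma~\ref{le:extend}, both it and its inverse extend to $X$. So the pairing is nondegenerate on $X$. By continuity it is positive definite on all of $X_\br$.

Choose $L=L_1\otimes L_1^\sigma$ with $L_1$ ample. By Lemmas \ref{le:ch2} and \ref{le:stable} and by (F2), the bundle $\cE$ has a flat unitary connection $\nabla_0$. The pairing is a holomorphic section of the flat unitary bundle $(\cE\otimes\cE^\sigma)^\vee$, so it is $\nabla_0$-horizontal. Define a logarithmic form $\omega$ by
$$
\nabla=\nabla_0-i\kappa\omega .
$$
By (F3) we have $\nabla_0\omega=0$. Flatness of $\nabla$ then gives $\omega\wedge\omega=0$. Both connections preserve the pairing, so their difference is skew-Hermitian on vectors tangent to $U_\br$. Thus $(\cE,\nabla_0,\omega)$ is a Hermitian pencil whose local system, with its pairing, is $\cL$.
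\end{proof}

\subsection{Proof of Theorem A}
The equivalence of Theorem~\ref{th:polar} commutes with automorphisms of $(X,D,\sigma)$. So it identifies the objects that are equivariant under a finite group of such automorphisms. When $X$ is simply connected, an equivariant structure on a pencil $(V,\omega)$ is a unitary action on $V$ under which $\omega$ is invariant.

For part (2), take $X=X_\Phi$ and $\Lambda=\Lambda_0+i\br$. Along the divisors $D_Z$ both conditions of Theorem~\ref{th:polar} hold automatically. On the side of pencils the residues are Hermitian, and on the side of local systems we have Lemma~\ref{le:local}. Every toric divisor is $W$-conjugate to some $\{e^{\alpha_j}=0\}$. There the exponents are the eigenvalues of $-i\kappa\tau(\varpi_j^\vee)$, and the monodromy is $Y_j$. It remains to apply Proposition~\ref{pr:pencils} and Lemma~\ref{le:star}.

For part (1), add the hyperplane at infinity to the reflection arrangement, and let $X$ be the maximal wonderful model \cite{dcp} of this projective arrangement. It is simply connected, and all its boundary components are real. The logarithmic forms are the $\sum t_\alpha\,d\log\alpha$, and their residues are integer combinations of the $t_\alpha$. So for $\Lambda=i\br$ both conditions of Theorem~\ref{th:polar} are automatic. The equivariant fundamental group of $U$ is $B_W$ \cite{de3}. The proof of Lemma~\ref{le:star} applies, with the Weyl chamber in place of $\mathsf A$.

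For part (3), consider the subgroup of the unit circle generated by the phases of the eigenvalues of all $Y_j$. It is finitely generated. Let $N$ be the order of its torsion subgroup. Then its $N$-th powers form a free abelian group. Lifting a basis, we write this group as $e^{2\pi i\Lambda_0}$ with $\Lambda_0\cap\bz=0$.

Pull the local system back to the torus $\fh/NP^\vee$. Let $X$ be the minimal wonderful model of the pulled back arrangement, built from the same fan. The monodromies around its toric divisors are conjugate to the $Y_j^N$, and its other boundary components are real. So Theorem~\ref{th:polar} applies, equivariantly for $\widehat W/NP^\vee$. The logarithmic forms on $X$ are those in the statement, by the argument of Proposition~\ref{pr:pencils}. \qed

\begin{cor}\label{co:cone}
The space of $*$-representations of $B_W$ on $\bc^m$ is homeomorphic to the space of unitary $\ft_\Phi\rtimes W$-module structures on $\bc^m$. In particular, it deformation retracts onto $\Hom(W,U(m))$.
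\end{cor}
\begin{proof}
Monodromy is a continuous map, and it is bijective by Theorem~A. By Lemma~\ref{le:cross}, whose proof also works in the rational case, $\|t_{\alpha_j}\|=\|\log_q|\rho_q(\sT_j)|\|$. So the map is proper, hence a homeomorphism. The retraction rescales all the $t_\alpha$.
\end{proof}

\subsection{Hecke algebras}
Let $k:\Phi\to\br$ be $W$-invariant. For the affine node put $k_0=k_\theta$, where $\theta$ is the highest root. The affine Hecke algebra is the quotient of $\bc\widehat B$ by the relations $(\sT_j-q^{k_j})(\sT_j+q^{-k_j})=0$. The graded Hecke algebra is the quotient of $U(\ft_\Phi^{trig})\rtimes W$ by the relations $t_\alpha=k_\alpha s_\alpha$, see \cite{tl}. Both inherit $*$-structures.

\begin{cor}\label{co:hecke}
The equivalence of Theorem~A(2) restricts to an equivalence between unitary modules over the graded and the affine Hecke algebra, subject to the same conditions on eigenvalues.
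\end{cor}
\begin{proof}
By Lemma~\ref{le:cross}, $\rho_q(\sT_j)$ is conjugate to $s_\alpha q^{t_\alpha}$, where $\alpha$ is the root of the $j$-th wall. The operators $s_\alpha$ and $t_\alpha$ commute and are Hermitian. So the quadratic relation holds if and only if $t_\alpha=\pm k_\alpha$ on the $\pm1$-eigenspace of $s_\alpha$.
\end{proof}

\section{The spectrum of a flat pencil}

\subsection{Eigenvalues and projections}
Let $(\cE,\nabla_0,\omega)$ be a flat pencil. In a local basis $\theta_1,\dots,\theta_n$ of $\Omega^1_X(\log D)$ we have $\omega=\sum_jH_j\theta_j$, where the $H_j$ are regular and commute. We call the pencil \emph{generically semisimple} if the $H_j$ are diagonalizable at a general point. In that case there is a dense Zariski open set $U'\subset U$ on which they are diagonalizable with a constant number $m$ of joint eigenvalues. Locally on $U'$,
\begin{equation}\label{eq:dec}
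\omega=\sum_{a=1}^m\lambda_aP_a,\qquad P_aP_b=\delta_{ab}P_a,\qquad \sum_aP_a=1,
\end{equation}
where the $P_a$ are nonzero and the $\lambda_a$ are distinct scalar $1$-forms. We compute in a $\nabla_0$-horizontal frame, and for $a\neq b$ we put
$$
\beta_{ba}=P_b\,dP_a\,P_a .
$$
The following identities are familiar from the theory of integrable time-dependent Hamiltonians \cite{sy}.

\begin{lem}\label{le:wedge}
We have
$$
dP_a=\sum_{b\neq a}(\beta_{ba}-\beta_{ab}),\qquad d\lambda_a=0,\qquad(\lambda_a-\lambda_b)\wedge\beta_{ba}=0 .
$$
\end{lem}
\begin{proof}
Differentiate the relations $P_aP_b=\delta_{ab}P_a$. We get $P_a\,dP_c\,P_a=0$ for all $a,c$, and $P_b\,dP_c\,P_a=(\delta_{ca}-\delta_{cb})\beta_{ba}$ for $a\neq b$. This gives the first formula. The other two are the diagonal and the off-diagonal blocks of
\[
0=d\omega=\sum_c(d\lambda_c\,P_c-\lambda_c\wedge dP_c).\qedhere
\]
\end{proof}

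The key observation is that a finite limit of the $P_a$ cannot vary with the direction of approach.

\begin{lem}\label{le:contract}
Let $Z$ be a polydisc of dimension $n$, and let $E=\{s=0\}$ be a coordinate hyperplane in it. Let $p:Z\to X$ be a holomorphic map which is generically a local isomorphism, sends $E$ to a single point $x$, and satisfies $p^{-1}(D)\subset E$. Suppose that the pullbacks of all the $P_a$ are holomorphic on $Z$. Then they are constant along $E$.
\end{lem}
\begin{proof}
We work near $E$ and omit $p^*$ from the notation. The forms $\theta_j$ have at most logarithmic poles along $E$. Write $\lambda_a=\sum_j\mu_{aj}\theta_j$. The functions $\mu_{aj}=\tr(H_jP_a)/\rk P_a$ are holomorphic. On $E$ they are eigenvalues of the fixed operators $H_j(x)$, so they are constant there. By Lemma~\ref{le:wedge} it is enough to show that each form $\beta_{ba}$ restricts to zero on $E$.

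Suppose first that $\mu_{aj}\neq\mu_{bj}$ on $E$ for some $j$. We have
$$
P_b\,dH_j\,P_a=(\mu_{aj}-\mu_{bj})\beta_{ba},
$$
and $H_j$ is constant along $E$. So $\beta_{ba}|_E=0$.

Suppose now that $\mu_{aj}=\mu_{bj}$ on $E$ for all $j$. Then $\lambda_a-\lambda_b$ is $s$ times a logarithmic form. So it is holomorphic and restricts to zero on $E$. It is also closed and nonzero. Therefore $\lambda_a-\lambda_b=d(s^ku)$, where $k\geq1$ and $u$ is holomorphic with $u|_E\not\equiv0$. Dividing the last identity of Lemma~\ref{le:wedge} by $s^{k-1}$, we get
$$
(ku\,ds+s\,du)\wedge\beta_{ba}=0 .
$$
At points of $E$ this reads $u\,ds\wedge\beta_{ba}=0$. So again $\beta_{ba}|_E=0$.
\end{proof}

\begin{thm}\label{th:dich}
For a generically semisimple flat pencil there is a divisor $D_\omega\subset X$, possibly empty, with the following properties.
\begin{enumerate}
\item Near any $x\notin D_\omega$ there is a decomposition \eqref{eq:dec} with holomorphic $P_a$ and closed logarithmic forms $\lambda_a$.
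\item If $x\in D_\omega$, then $\max_a\|P_a(x')\|\to\infty$ as $x'\in U'$ tends to $x$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $Y$ be the normalization of $X$ in the extension of $\bc(X)$ generated by the eigenvalues of the $H_j$. This extension is Galois, and its group $G$ permutes the indices $a$ faithfully. The $P_a$ are rational sections of the pullback of $\End\cE$ to $Y$, regular over $U'$. Since $Y$ is normal, the locus where some $P_a$ is not regular is a divisor. It is $G$-invariant. Let $D_\omega$ be its image in $X$.

Let $y\in Y$ lie over $x\notin D_\omega$, and let $g\in G$ fix $y$. Then $P_{g(a)}(y)=P_a(y)$ for all $a$. The $P_a(y)$ are nonzero idempotents with zero pairwise products, so they are distinct. Hence $g=1$. Thus $Y\to X=Y/G$ is \'etale at $y$, and the $P_a$ descend to a neighborhood of $x$. Since $\lambda_a=\tr(\omega P_a)/\rk P_a$, this proves (1).

For (2), suppose that all the $P_a$ stay bounded along some sequence in $U'$ tending to $x$. We show that $x\notin D_\omega$. Replace $X$ by a Zariski neighborhood of $x$ on which $\cE$ is trivial. Then $P=(P_1,\dots,P_m)$ is a rational map from $Y$ to an affine space $\mathbb A$. Let $\mathbb P\supset\mathbb A$ be its projective closure, and let $\Gamma\subset Y\times\mathbb P$ be the closure of the graph of $P$. Lifting the sequence to $Y$ and passing to a subsequence, we find $y$ over $x$ such that the fiber $\Gamma_y$ meets $\mathbb A$.

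We claim that $\Gamma_y\cap\mathbb A$ is finite. Otherwise $\Gamma_y$ contains an irreducible curve that meets $\mathbb A$. Blow up $\Gamma$ along this curve and normalize. Some prime divisor $E$ of the resulting variety maps onto the curve. Near a general point of $E$, both the variety and $E$ are smooth, $P$ is regular, and the preimage of $D$ is contained in $E$. Also $E$ maps to the point $x$. By Lemma~\ref{le:contract}, $P$ is constant along $E$. This contradicts the choice of $E$.

So $\Gamma_y$ has an isolated point, which lies in $\mathbb A$. The morphism $\Gamma\to Y$ is projective and birational, and $Y$ is normal. By Zariski's connectedness theorem, $\Gamma_y$ is this single point. Hence $\Gamma\to Y$ is finite near $y$, and by normality it is an isomorphism there. Thus $P$ is regular at $y$. By $G$-invariance it is regular at all points over $x$, so $x\notin D_\omega$.
\end{proof}

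\begin{cor}\label{co:real}
A Hermitian pencil is generically semisimple, and $D_\omega\cap X_\br=\emptyset$. The pairs $(x,P_a(x))$ with $x\in X_\br$ form an unramified $m$-sheeted covering of $X_\br$. Along $X_\br$ the $P_a$ are orthogonal projections and the $\lambda_a$ are real.
\end{cor}
\begin{proof}
At a point of $U_\br$, the $H_j$ are linear combinations of commuting Hermitian operators, so they are diagonalizable. The Jordan decomposition of $H_j$ over $\bc(X)$ specializes to its Jordan decomposition at a general point. So the nilpotent part vanishes at a general real point, hence identically.

On $U'\cap X_\br$ the $P_a$ are orthogonal projections, so they are bounded, and the $\lambda_a$ are real. This set is dense in $X_\br$. Now apply Theorem~\ref{th:dich}.
\end{proof}

Theorem~B follows from Theorem~\ref{th:dich}, Corollary~\ref{co:real} and Proposition~\ref{pr:pencils}.

\begin{example}
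The form $\left(\begin{smallmatrix}x&y\\ y&-x\end{smallmatrix}\right)dx$ on $\br^2$ is Hermitian and satisfies $\omega\wedge\omega=0$, but it is not closed. Its projections are bounded and have no limit at the origin. So commutativity of the Hamiltonians alone does not imply Theorem~B. The closed form $\left(\begin{smallmatrix}0&1\\ x&0\end{smallmatrix}\right)dx$ is not Hermitian, and it shows the second case of Theorem~\ref{th:dich}.
\end{example}

\begin{prop}\label{pr:flat}
On $X\setminus D_\omega$ the connection $\sum_aP_a\circ\nabla_0\circ P_a$ is flat.
\end{prop}
\begin{proof}
Its curvature on the image of $P_a$ is $P_a\,dP_a\wedge dP_a\,P_a=-\sum_{b\neq a}\beta_{ab}\wedge\beta_{ba}$. On $U'$, both factors of the $b$-th term are multiples of the scalar form $\lambda_a-\lambda_b$, by Lemma~\ref{le:wedge}. So each term vanishes.
\end{proof}

For a unitary $\ft^{trig}_\Phi\rtimes W$-module $V$, this connection defines a unitary representation of $\pi_1^W(X_\Phi^{comp})$ on $V$. It permutes the subspaces $V_a$ according to the monodromy of $\cS_V$. We define $K_I$ as the image of $\cac_I$.

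\section{The crystal limit}

\subsection{Proof of Theorem C}
By Theorem~B, along the path $\gamma_I$ we have
$$
H(s)=\sum_{a\in\cS}\ell_a(s)\Pi_a(s),\qquad \ell_a(s)=\frac{c_I(a)}{s}+r_a(s).
$$
Here the $\Pi_a(s)$ are orthogonal projections with $\Pi_a(-1)=P_a$. They are continuous and piecewise analytic on the whole of $[-1,1]$. The $r_a$ are real, bounded and piecewise analytic. Taking residues gives $t_I=\sum_ac_I(a)\Pi_a(0)$.

The tangent vectors killed by some $\lambda_a-\lambda_b$, $a\ne b$, form a nowhere dense closed subset of the tangent bundle of $U_\br$. Take $\gamma_I$ to be a broken line in analytic charts of $X_\Phi^{comp}$, with generic vertices. Then each difference $\ell_a-\ell_b$ has finitely many zeros.

Put $A=\sum_a\Pi_a'\Pi_a$. It is bounded and skew-Hermitian, and it satisfies $[A,\Pi_a]=\Pi_a'$ and $\Pi_aA\Pi_a=0$. Let $K(s)$ be the solution of $K'=AK$ with $K(-1)=1$. This is the parallel transport of the connection in Proposition~\ref{pr:flat}. So $K(s)P_a=\Pi_a(s)K(s)$ and $K_I=w_IK(1)$. Define
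$$
\phi_a(s)=c_I(a)\log|s|+\int_{-1}^sr_a,\qquad G(s)=K(s)\sum_ae^{i\kappa\phi_a(s)}P_a .
$$
Then $G$ is unitary, $G(-1)=1$, and $G'=(A+i\kappa H)G$ for $s\neq0$. Let $\Psi$ be the solution from Lemma~\ref{le:cross}, and put $Z=G^{-1}\Psi$. By \eqref{eq:ode},
\begin{equation}\label{eq:Z}
Z'=-BZ\quad\text{for }s\neq0,\qquad B=G^{-1}AG=\sum_{a\neq b}e^{i\kappa(\phi_b-\phi_a)}P_aK^{-1}AKP_b .
\end{equation}

The function $Z$ is continuous at $0$. Indeed, for fixed $\kappa$ and $s\to0$ from either side,
$$
G(s)=|s|^{i\kappa t_I}G_0+o(1),\qquad G_0=K(0)\sum_a\exp\Big(i\kappa\int_{-1}^0r_a\Big)P_a .
$$
Comparing with \eqref{eq:near}, we see that both one-sided limits of $Z$ equal $G_0^{-1}N$.

Put $M(s)=\int_{-1}^sB$. We claim that $M\to0$ uniformly as $\kappa\to\infty$. The norm $\|B\|=\|A\|$ is bounded independently of $\kappa$. So the $\varepsilon$-neighborhoods of $0$, of the corners of the path and of the zeros of the $\ell_a-\ell_b$ contribute $O(\varepsilon)$ to $M$. On the rest of the interval the phases in \eqref{eq:Z} are smooth, with derivatives bounded away from zero. Integration by parts bounds this contribution by $O_\varepsilon(\kappa^{-1})$. This proves the claim.

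Since $Z$ is continuous, we can integrate \eqref{eq:Z} across $0$. Integrating by parts, we get
$$
Z(s)-1=-M(s)Z(s)-\int_{-1}^sMBZ .
$$
As $Z$ is unitary, it follows that $Z\to1$ uniformly. Now Lemma~\ref{le:cross} gives
$$
\sgn\rho_q(\Delta_I)=w_IG(1)Z(1)=K_I\sum_ae^{i\kappa\phi_a(1)}P_a+o(1).
$$
Finally, $N=G_0Z(0)$ and $G_0^{-1}t_IG_0=\sum_ac_I(a)P_a$. Therefore
$$
\log_q|\rho_q(\Delta_I)|=N^{-1}t_IN=\sum_ac_I(a)P_a+o(1).
$$
This proves Theorem~C with $\phi_I(a)=\phi_a(1)$. \qed

\begin{rem}
The proof uses only Corollary~\ref{co:real}, equivariance, and the form of $\omega$ along $\gamma_I$. So it applies to the rational connections of Theorem~A(1), on the minimal wonderful model. It also applies to those of Theorem~A(3), where the real locus of the model is a finite unramified covering of $X_\Phi^{comp}$.
\end{rem}

\subsection{Recognizing the crystal}
Theorem~C allows one to determine the covering $\cS_V$ from the braid group action alone. Let $\mathbf B$ be a finite set with permutations $\xi_I$ and $\xi_g$, $g\in\Omega$, and with functions $\mathbf c_I:\mathbf B\to\br$. The model to keep in mind is a crystal, with its partial Sch\"utzenberger involutions and the values of the Casimir operators on its components. We call $\mathbf B$ \emph{separated} if the functions $\mathbf c_I\circ\xi$ separate its points, where $\xi$ runs over the group generated by the given permutations.

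\begin{cor}\label{co:crystal}
Let $V$ be a unitary $\ft_\Phi^{trig}\rtimes W$-module, and let $\mathbf B$ be separated. Suppose that $V$ has orthonormal bases indexed by $\mathbf B$ and depending on $q$, in which, as $q\to0$,
\begin{itemize}
\item $\sgn\rho_q(\Delta_I)$ and $\rho_q(g)$ tend to monomial matrices with underlying permutations $\xi_I$ and $\xi_g$;
\item $\log_q|\rho_q(\Delta_I)|$ tends to the diagonal matrix $\mathbf c_I$.
\end{itemize}
Then $Q(C)$ has simple spectrum on $V$ for generic $C$. Moreover, there is a unique bijection $\cS\to\mathbf B$ which takes $\cac_I$, $g$ and $c_I$ to $\xi_I$, $\xi_g$ and $\mathbf c_I$.
\end{cor}
\begin{proof}
Choose a sequence $q\to0$ along which the bases converge. Let $\mathcal A'\simeq\bc^{\mathbf B}$ be the algebra of operators that are diagonal in the limit basis, and put $\mathcal A=\bigoplus_a\bc P_a\simeq\bc^{\cS}$.

The limit of $\sgn\rho_q(\Delta_I)$ normalizes $\mathcal A'$ and acts on it by $\xi_I$. By Theorem~C it also normalizes $\mathcal A$ and acts on it by $\cac_I$. The same holds for $g\in\Omega$, by equivariance. The limit of $\log_q|\rho_q(\Delta_I)|$ is the element $\mathbf c_I$ of $\mathcal A'$ and also the element $c_I$ of $\mathcal A$.

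So the algebra $\mathcal A\cap\mathcal A'$ contains all the functions $\mathbf c_I\circ\xi$. They separate points, so it equals $\mathcal A'$. Since $\mathcal A'$ is maximal commutative in $\End V$, we get $\mathcal A=\mathcal A'$. Hence all the $P_a$ have rank one, and comparing minimal idempotents gives the bijection. It is unique because $\mathbf B$ is separated.
\end{proof}

\end{document}
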